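# Sharp trace-norm rates in the Hartree-to-Vlasov limit: smooth data, rough data and Slater determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafleche and Saffirio proved that the Hartree dynamics with a Coulomb or milder interaction stays within $O(\hbar)$, in trace norm, of a quantized smooth Vlasov solution. We show that under their hypotheses the rate is $\hbar^2$, and that this is sharp. We then remove all smoothness assumptions. For Slater determinants with Coulomb interaction we obtain the rate $\hbar^{1/2-o(1)}$ on every finite time interval, and the exponent $1/2$ is optimal. These upper bounds also hold for the Hartree–Fock equation. As a by-product, we bound the density and the eighth momentum moment of the Coulomb Hartree dynamics on every finite time interval, uniformly in $\hbar$.

## 1. Introduction

### 1.1 Setting

Let $d\in\{2,3\}$, $-1<a\le d-2$ and $K=\pm|x|^{-a}$, with $K=\pm\log|x|$ if $a=0$. The *Coulomb case* is $d=3$, $a=1$, with either sign.

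Let $0<\hbar\le1$, $h=2\pi\hbar$, $p=-i\hbar\nabla$ and $\operatorname{tr}=h^d\operatorname{Tr}$. For operators, $\|A\|_1=\operatorname{tr}|A|$, $\|A\|$ is the operator norm, and $\{A,B\}=\frac1{i\hbar}[A,B]$. Densities are defined by $\int\varphi\rho_A=\operatorname{tr}(\varphi A)$ and $\rho_f=\int f\,d\xi$. We compare

$$\partial_t\gamma=\{H_\gamma,\gamma\},\qquad H_\gamma=\tfrac12|p|^2+K*\rho_\gamma-\kappa X_\gamma,\tag{H}$$

$$\partial_tf+\xi\cdot\nabla_xf-\nabla K*\rho_f\cdot\nabla_\xi f=0.\tag{V}$$

Here $X_\gamma$ has kernel $h^dK(x-y)\gamma(x,y)$. The Hartree equation is $\kappa=0$. When $a>0$ we also allow $\kappa=1$, the Hartree–Fock equation. Potentials matter only modulo constants.

A solution of (H) is $\gamma(t)=U(t)\gamma_0U(t)^*$, where $\gamma_0\ge0$ is trace class and $U$ is the unitary propagator of $H_{\gamma(t)}$. Our solutions of (V) have bounded density. Their force is log-Lipschitz, and $f(t)=f_0\circ\Phi_t^{-1}$ for the measure-preserving characteristic flow $\Phi_t$.

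For $z=(x,\xi)$ put $G_\tau(z)=(\pi\tau)^{-d}e^{-|z|^2/\tau}$. The Weyl and Toeplitz quantizations are

$$\operatorname{Op}f(x,y)=h^{-d}\!\int f\big(\tfrac{x+y}2,\xi\big)e^{i(x-y)\cdot\xi/\hbar}d\xi,\qquad \mathcal Qf=\operatorname{Op}(G_\hbar*f)=h^{-d}\!\int f(z)\Pi_z\,dz,$$

where $\Pi_z$ projects onto the Gaussian coherent state at $z$. The map $\mathcal Q$ preserves positivity, $\mathcal Q1=1$, and $\|\mathcal Qf\|_1\le\|f\|_1$.

The quantum derivatives are $D_xA=[\nabla,A]$ and $D_\xi A=\{x,A\}$, so that $D\operatorname{Op}f=\operatorname{Op}\nabla f$. We use the norms

$$\|u\|_{-1}=\sup\{|\operatorname{tr}(Au)|:\|A\|+\|DA\|\le1\},\qquad \|f\|_{H^k_n}=\sum_{|\alpha|\le k}\|\langle z\rangle^n\partial^\alpha f\|_{L^2}.$$

### 1.2 Previous results

The best trace-norm result for these interactions is due to Lafleche and Saffirio [LS, Theorem 1.1]. For $a>\max(d/2-2,-1)$ and smooth data, they prove

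$$\|\gamma(t)-\operatorname{Op}f(t)\|_1\le C_t\big(\|\gamma_0-\operatorname{Op}f_0\|_1+\hbar\big).$$

In the Coulomb case they assume $f_0\in W^{13,\infty}_4\cap H^{13}_{12}$. They expect the rate $\hbar$ to be optimal. The closest other results are the following.

* Chong, Lafleche and Saffirio [CLS2] obtained the rate $\hbar$ in $L^2$ for the Coulomb case. Chong and You [CY] extended the trace-norm rate $\hbar$ to magnetic fields. Both need smooth data.
* The rate $\hbar^2$ was obtained in other settings. Smith [Sm] treats regular integrable kernels at positive density, in Sobolev norms. Hadama and Hong [HH] treat small regular data with $1<a<5/3$, in $L^2$. Neither covers the Coulomb interaction.
* For pure states, the rates known to us are in weak topologies. Benedikter, Porta, Saffirio and Schlein [BPSS] treat smooth kernels. Iacobelli and Lafleche [IL] obtain $\sqrt\hbar\,e^{C\sqrt{|\log\hbar|}}$ for Coulomb in a Wasserstein pseudometric, as long as $\rho_\gamma$ is bounded uniformly in $\hbar$.
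* For large Coulomb data, that bound was known for short times [La]. Moments propagate globally for $a\le4/5$ [La, CLS1]. The global Coulomb problem is stated as open in [IL].

### 1.3 New results

**Theorem 1 (smooth data).** *Suppose $\|f(t)\|_{H^7_4}\le M$ on $[0,T]$. Then every solution of (H) satisfies, with $C=C(d,a,M)$,*

$$\|\gamma(t)-\operatorname{Op}f(t)\|_1\le e^{Ct}\big(\|\gamma_0-\operatorname{Op}f_0\|_1+Ct\hbar^2\big),\qquad 0\le t\le T.$$

*If $\kappa=0$, $f_0=G_1$ and $\gamma_0=\operatorname{Op}f_0$, then $\liminf_{\hbar\to0}\hbar^{-2}\|\gamma(t)-\operatorname{Op}f(t)\|_1>0$ for every small $t>0$.*

Under the hypotheses of [LS, Theorem 1.1], it is shown in [LS, Proposition A.1] that $f\in L^\infty_{\rm loc}(\mathbb R_+;H^{\sigma+1}_\sigma)$ with $\sigma\ge6$. So Theorem 1 improves that theorem in all its cases.

The main result needs no derivative of $f_0$. Set

$$m(\varepsilon)=\sup_{|z|\le\varepsilon}\|f_0(\cdot+z)-f_0\|_1,\qquad\delta=\|\gamma_0-\mathcal Qf_0\|_1 .$$

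**Theorem 2 (rough data).** *Suppose $0\le f_0\le M\langle\xi\rangle^{-8}$, $\|f_0\|_1\le M$, $\operatorname{tr}\gamma_0\le M$, and $\rho_f\le M$ on $[0,T]$. Let $\eta\in[\hbar,1]$ and assume one of the following:*

1. *$\delta\le\eta$;*
2. *$\gamma_0\le M\langle p\rangle^{-8}$ and $\|\gamma_0-\mathcal Qf_0\|_{-1}\le\eta$.*

*Then for all $\varepsilon\in[\sqrt\hbar,1]$ and $t\in[0,T]$,*

$$\|\gamma(t)-\mathcal Qf(t)\|_1\le\delta+2m(\varepsilon)+\frac\Lambda\varepsilon\big(\eta+\sqrt\hbar\,m(\varepsilon)\big).\tag{1}$$

*Here $\Lambda=C$ if $a<d-2$, $\Lambda=Ce^{C\sqrt{|\log\eta|}}$ if $a=d-2$, and $C=C(d,a,M,T)\ge1$.*

Two consequences are immediate.

* For fixed $f$, take $\eta=\delta+\hbar$ small and $\varepsilon=\Lambda\sqrt\eta$. The error is at most $\delta+3m(\Lambda\sqrt\eta)+\sqrt\eta$. Thus trace-norm convergence at time zero propagates to $[0,T]$, with no other assumption on $\gamma_0$.
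* If $m(\varepsilon)\le M\varepsilon^s$ with $0<s\le1$, and $\delta\le\hbar^{(1+s)/2}$, then $\varepsilon=\sqrt\hbar$ gives the error $O(\Lambda\hbar^{s/2})$.

In the Coulomb case the hypothesis on $\rho_f$ holds for every $T$, with a larger $M$, once $\int\langle\xi\rangle^8f_0\le M$. Indeed, Lions and Perthame [LP] give a global solution with $\int|\xi|^7f\le C(M,T)$. Hence $\rho_f$ is bounded in $L^1\cap L^{10/3}$, the force is bounded, and

$$f(t)\le C(M,T)\langle\xi\rangle^{-8}.\tag{2}$$

This solution is unique among those with bounded density [Lo].

**Corollary 3.** *Consider the Coulomb case, with $\kappa\in\{0,1\}$ and any $T<\infty$.*

*(a) (Slater determinants.) Let $\gamma_0$ be an orthogonal projection with*

$$M^{-1}\le\operatorname{tr}\gamma_0\le M,\qquad\gamma_0\le M\langle p\rangle^{-8},\qquad\|D\gamma_0\|_1\le M.$$

*Let $f_0(z)=\operatorname{Tr}(\Pi_z\gamma_0)$ be its Husimi function. Then on $[0,T]$, with $c,C>0$ depending only on $M$ and $T$,*

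$$c\sqrt\hbar\le\|\gamma(t)-\mathcal Qf(t)\|_1\le C\sqrt\hbar\,e^{C\sqrt{|\log\hbar|}}.$$

*(b) (Patches.) The same upper bound, with $C=C(\Omega,T)$, holds if $f_0=\mathbf 1_\Omega$ and $\gamma_0=\mathcal Qf_0$, where $\Omega$ is bounded, of positive measure and of finite perimeter. If $K=+|x|^{-1}$, the error is at least $\sqrt\hbar$ for all large $t$ and small $\hbar$, although it vanishes at $t=0$.*

The bound on $D\gamma_0$ is the standard commutator condition of [BPS]. The hypotheses of (a) hold, for example, for $\gamma_0=\mathbf 1(|p|^2+|x|^2\le1)$ with $\hbar$ small.

**Theorem 4 (uniform bounds).** *In the Coulomb case with $\kappa=0$, suppose $\gamma_0\le M\langle p\rangle^{-8}$ and $\operatorname{tr}(\langle p\rangle^8\gamma_0)\le M$. For every $T$ there is $C=C(M,T)$ such that, for all $\hbar\in(0,1]$ and $t\in[0,T]$,*

$$\gamma(t)\le C\langle p\rangle^{-8},\qquad\operatorname{tr}(\langle p\rangle^8\gamma(t))\le C,\qquad\rho_\gamma(t)\le C.$$

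We do not know whether the factor $e^{C\sqrt{|\log\hbar|}}$ can be removed. We prove optimality of the exponent $s/2$ only for $s=1$.

**Method and credit.** Theorem 1 combines the scheme of [LS] with the classical cubic cancellation in the Wigner equation, also used in [HH].

For Theorem 2 we first estimate the density in a weak norm and then upgrade by regularizing the data, in the manner of Bona and Smith. The weak estimate would need a weighted operator bound on $\gamma(t)$, of the kind used in [La], and none is available. The main new device is an auxiliary state that has this bound by construction and solves (H) up to a small trace-class error.

The Gaussian decomposition of $K$ is from [LS]. Weighting position and momentum differently, to turn $\log$ into $\sqrt{\log}$, is an idea of Lazarovici–Pickl and of Iacobelli; see [IL]. Lemma 8 uses a commutator identity of Constantin–E–Titi type.

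## 2. Commutator estimates

Put $w=\langle p\rangle^{-4}$ and $\beta(V)=\sum_{j=1}^4\hbar^{j-1}\|\nabla^jV\|_\infty$. Since $w^{-1}$ is a differential operator of order four, Leibniz's rule gives

$$\|\{w^{-1},V\}w\|\le C\beta(V).\tag{3}$$

If $F=\int e^{ik\cdot x}\nu(dk)$, let $\|F\|_{\mathcal A}$ be the total variation of $\nu$. If $\nabla V=\int e^{ik\cdot x}\nu(dk)$, the fundamental theorem of calculus applied to $V(x)-V(y)$ gives

$$\{V,A\}=\int_0^1\!\!\int e^{i\theta k\cdot x}(D_\xi A)e^{i(1-\theta)k\cdot x}\cdot\nu(dk)\,d\theta.\tag{4}$$

Thus $\{V,A\}$ is bounded by $\|\nabla V\|_{\mathcal A}$ times the norm of $D_\xi A$, both in operator norm and in trace norm.

Let $\phi_\ell(x)=e^{-|x|^2/\ell^2}$. By scaling, $\nabla K=c_K\int_0^\infty\nabla\phi_\ell\,\ell^{-a-1}d\ell$. For $0\le r\le r'\le1$ define

$$K_{[r,r']}=c_K\int_r^{r'}\phi_\ell\,\ell^{-a-1}d\ell,\qquad K_r=K-K_{[0,r]}.$$

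Then $K_{[0,1]}\in L^1$. Since $a>-1$, we have $\|\nabla^jK_1\|_{\mathcal A}<\infty$ for all $j\ge1$. We also use

$$\phi_\ell=c_d\,\ell^{-d}\,\phi_{\ell/\sqrt2}*\phi_{\ell/\sqrt2}.\tag{5}$$

**Lemma 5.** *Let $\|\rho\|_1,\|\rho\|_\infty\le M$, $r\in[\hbar,1]$, $V=K_r*\rho$ and $L=1+\int_r^1\ell^{d-3-a}d\ell$. Then*

$$\beta(V)\le C,\qquad\|\nabla K_{[0,r]}*\rho\|_\infty\le Cr,\qquad\|\nabla^2V\|_\infty\le CL,\qquad\|\{\nabla V,A\}\|\le CL\|D_\xi A\|.$$

*Proof.* The first three bounds follow from $\|\nabla^j\phi_\ell*\rho\|_\infty\le C\ell^{d-j}$ and $a\le d-2$.

For the last, (4) handles $K_1*\rho$. Factor $\partial_j\phi_\ell=\ell^{-1}\chi_1\chi_2$, where each $\chi_i$ is a fixed Schwartz function of $x/\ell$. With $\chi^y=\chi(\cdot-y)$,

$$\{(\chi_1\chi_2)*\rho,A\}=\int\rho(y)\big(\chi_1^y\{\chi_2^y,A\}+\{\chi_1^y,A\}\chi_2^y\big)dy .$$

Insert (4) and integrate in $y$ first. This produces multiplication by $\int\rho(y)e^{-ik\cdot y}\chi_i^y\,dy$, a function bounded by $C\ell^d$. Since $\|\nabla\chi_i\|_{\mathcal A}\le C/\ell$, we get $\|\{\nabla\phi_\ell*\rho,A\}\|\le C\ell^{d-2}\|D_\xi A\|$. Now integrate in $\ell$. ∎

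**Lemma 6.** *Let $\phi$ be a translate of $\phi_\ell$. Then*

$$\|\phi w\|_1\le C\ell^{d/2}(\ell+\hbar)^{d/2},\qquad\|\phi w\|\le C\min\big(1,(\ell/\hbar)^{d/2}\big).\tag{6}$$

*If $\ell\ge\hbar/2$ and $\omega$ is self-adjoint (and trace class in the second bound), then*

$$\|\{\phi,\omega\}\|_1\le C\ell^{d-1}\|w^{-1}D_\xi\omega\|,\qquad|\operatorname{tr}(\{A,\phi\}\omega)|\le C\ell^{d-1}\|D_\xi A\|\,\|w^{-1}\omega\|.\tag{7}$$

*Proof.* The operator $\phi w$ is unitarily equivalent to $\phi_{\ell/\hbar}\langle-i\nabla\rangle^{-4}$. The Birman–Solomyak inequality [Si, Theorem 4.5] states that

$$\operatorname{Tr}|F_1(x)F_2(-i\nabla)|\le C\|F_1\|_{\ell^1L^2}\|F_2\|_{\ell^1L^2},$$

where $\|F\|_{\ell^1L^2}$ is the sum of the $L^2$ norms over the unit lattice cubes. Since $4>d$, this gives the first bound in (6). The second follows from the Hilbert–Schmidt norm.

For (7), write $\phi=\chi^2$, so that $\{\phi,\omega\}=\chi\{\chi,\omega\}+\{\chi,\omega\}\chi$. These two terms are adjoint. As $\chi$ commutes with the exponentials in (4),

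$$\|\chi\{\chi,\omega\}\|_1\le C\ell^{-1}\|\chi D_\xi\omega\|_1\le C\ell^{-1}\|\chi w\|_1\|w^{-1}D_\xi\omega\|.$$

Likewise $|\operatorname{tr}(\{A,\phi\}\omega)|\le2\|\{\chi,A\}\|\,\|\chi\omega\|_1\le C\ell^{-1}\|D_\xi A\|\,\|\chi w\|_1\|w^{-1}\omega\|$. Apply (6) to $\chi$. ∎

We say that $W$ has *cost at most $c$* if $W=\int\phi_\ell(\cdot-y)\,\varsigma(d\ell,dy)$ for a measure $\varsigma$ supported in $\{\ell\ge\hbar/2\}$ with $\int\ell^{d-1}d|\varsigma|\le c$. Then (7) holds for $W$, with $c$ in place of $\ell^{d-1}$. For example, $K_{[\hbar,r]}*\rho$ has cost at most $Cr\|\rho\|_1$.

**Lemma 7.** *For self-adjoint trace-class $u$, set $P_u=K_{[0,\hbar]}*\rho_u-\kappa X_u$. Then $\|P_uw\|_1\le C\hbar^2\|u\|_1$. Consequently, for self-adjoint $\omega$,*

$$\|\{P_u,\omega\}\|_1\le C\hbar\|u\|_1\|w^{-1}\omega\|.$$

*Proof.* By (6) and $a<d/2$, the first term contributes at most

$$C\|u\|_1\int_0^\hbar(\ell\hbar)^{d/2}\ell^{-a-1}d\ell=C\hbar^{d-a}\|u\|_1.$$

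For the exchange term, where $a>0$, it suffices to treat $u=|\psi\rangle\langle\psi|$. By (5), with $\chi_y=\phi_\ell(\cdot-y)$,

$$X_u=ch^d\int_0^\infty\!\!\int\chi_y^2\,u\,\chi_y^2\,dy\,\ell^{-a-1-d}d\ell .$$

We have $\operatorname{Tr}|\chi_y^2u\chi_y^2w|\le\|\chi_yw\|\,\|\chi_y\psi\|_{L^2}^2$. Integrating in $y$ and using (6),

$$\|X_uw\|_1\le Ch^d\|u\|_1\int_0^\infty\min\big(1,(\ell/\hbar)^{d/2}\big)\ell^{-a-1}d\ell=C\hbar^{d-a}\|u\|_1 .$$

Finally, $d-a\ge2$. ∎

**Duhamel's formula.** If $\partial_t\omega=\{H_\gamma,\omega\}+S$, then

$$\|\gamma(t)-\omega(t)\|_1\le\|\gamma_0-\omega(0)\|_1+\int_0^t\|S\|_1\,ds.\tag{8}$$

Every $\omega$ used below is self-adjoint and maps $L^2$ boundedly into $H^4$, and $P_\gamma:H^4\to L^2$ is bounded by Lemma 7. So (8) follows by differentiating $\langle U\psi,\omega U\psi\rangle$. When $a\le0$, first remove the unbounded smooth potential by the gauge factor $\exp(\frac i\hbar\int_0^tK_1*\rho_\gamma\,ds)$, which preserves $H^4$.

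## 3. Proof of Theorem 1

**Symbol bounds.** We use

$$\|\operatorname{Op}g\|_1\le C\|g\|_{H^4_4},\qquad\|w^{-1}\operatorname{Op}g\|\le C\|g\|_{H^5_4}.\tag{9}$$

To prove these, recall that $\operatorname{tr}|\operatorname{Op}g|^2=\|g\|_{L^2}^2$. Left multiplication by $x$ and $p$ acts on symbols as $x+\frac{i\hbar}2\nabla_\xi$ and $\xi-\frac{i\hbar}2\nabla_x$. The first bound is then Cauchy–Schwarz for the product $(\langle x\rangle^{-2}\langle p\rangle^{-2})(\langle p\rangle^2\langle x\rangle^2\operatorname{Op}g)$.

The symbol of $w^{-1}\operatorname{Op}g$ is a sum of terms $\hbar^j\xi^\alpha\nabla_x^jg$ with $j+|\alpha|\le4$. For $j\le1$, use $\|\operatorname{Op}q\|\le\|q\|_{\mathcal A}\le C\|q\|_{H^4}$. For $j\ge2$, use $\|\operatorname{Op}q\|\le h^{-d/2}\|q\|_{L^2}$.

**The remainder.** Let $\omega=\operatorname{Op}f$, $u=\gamma-\omega$ and $V=K*\rho_f$. The density $\rho_f$ is bounded in $L^1\cap H^7$. Splitting $K=K_1+K_{[0,1]}$ shows that $\|\nabla^jV\|_{\mathcal A}\le C$ for $1\le j\le3$.

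Equation (V) reads $\partial_t\omega=\{\frac12|p|^2+V,\omega\}-R$, where

$$R(x,y)=\frac1{i\hbar}\Big(V(x)-V(y)-(x-y)\cdot\nabla V\big(\tfrac{x+y}2\big)\Big)\omega(x,y).$$

By Taylor's formula, the bracket equals

$$\frac12\int_{-1/2}^{1/2}\big(\tfrac12-|\theta|\big)^2\,\nabla^3V\big(\tfrac{x+y}2+\theta(x-y)\big):(x-y)^{\otimes3}\,d\theta.$$

Writing $\nabla^3V=\int e^{ik\cdot x}\nu(dk)$, we obtain

$$R=-\frac{\hbar^2}2\int_{-1/2}^{1/2}\big(\tfrac12-|\theta|\big)^2\!\int e^{i(\frac12+\theta)k\cdot x}\operatorname{Op}(\nabla_\xi^3f)\,e^{i(\frac12-\theta)k\cdot x}:\nu(dk)\,d\theta.\tag{10}$$

Hence $\|R\|_1\le C\hbar^2$ by (9).

**The exchange term.** Let $\kappa=1$, so that $d=3$ and $0<a\le1$. Write $f=\iint\hat f(k,v)e^{i(k\cdot x+v\cdot\xi)}dk\,dv$. The kernel of $e^{i(k\cdot x+v\cdot p)}$ is supported on $y-x=\hbar v$, so

$$X_\omega=h^3\iint K(\hbar v)\hat f(k,v)\,e^{i(k\cdot x+v\cdot p)}dk\,dv .$$

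We have $\|\{e^{i(k\cdot x+v\cdot p)},\omega\}\|_1\le|(k,v)|\,\|D\omega\|_1$ and $|v|^{-a}\langle(k,v)\rangle^{-4}\in L^2(\mathbb R^6)$. Therefore

$$\|\{X_\omega,\omega\}\|_1\le C\hbar^{3-a}\|f\|_{H^5}\|D\omega\|_1\le C\hbar^2.$$

**The upper bound.** We can write

$$\partial_t\omega=\{H_\gamma,\omega\}-\{K_1*\rho_u+K_{[\hbar,1]}*\rho_u+P_u,\ \omega\}+\kappa\{X_\omega,\omega\}-R .$$

By (4), (7), Lemma 7 and (9), the second bracket has trace norm at most $C\|u\|_1$. Now (8) and Gronwall's lemma give the stated bound.

**Sharpness.** The datum $\gamma_0=\operatorname{Op}G_1=\mathcal QG_{1-\hbar}$ is nonnegative, and $\|u(s)\|_1\le Cs\hbar^2$.

Let $q=\nabla^3V:\nabla^3_\xi f$. At time zero, $\nabla^3V\not\equiv0$, because its Fourier transform is a nonzero multiple of $k^{\otimes3}|k|^{a-d}\hat\rho_f$. Where $\nabla^3V(0,x)\ne0$, the Fourier transform of $q(0,x,\cdot)$ is a nonzero cubic polynomial times a Gaussian. So we can fix $\varphi\in C_c^\infty(\mathbb R^{2d})$ with $\int\varphi\,q(0)\neq0$.

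Put $A=\operatorname{Op}\varphi$. By (4), $\|\nabla K_\hbar\|_{\mathcal A}\le C\hbar^{-2}$ and $\|P_uw\|\le h^{-d}\|P_uw\|_1$, we have

$$\|\{A,H_\gamma\}\|\le C+C\hbar^{-2}\|u\|_1\le C.$$

Testing $\partial_tu=\{H_\gamma,u\}+\{K*\rho_u,\omega\}+R$ against $A$ therefore gives

$$\operatorname{tr}(Au(t))=\int_0^t\operatorname{tr}(AR)\,ds+O(t^2\hbar^2).$$

The operator inside (10) has symbol $e^{ik\cdot x}\nabla_\xi^3f(x,\xi-\hbar\theta k)$. By dominated convergence, $\hbar^{-2}\operatorname{tr}(AR(s))\to-\frac1{24}\int\varphi\,q(s)$, boundedly in $s$.

This limit is continuous in $s$. Indeed, $\partial_tf\in L^\infty_tL^2$, so $f\in C_tH^6_{7/2}$ by interpolation. Since $\|A\|\le C$, we conclude that $\liminf\hbar^{-2}\|u(t)\|_1\ge ct-Ct^2$ for small $t$. ∎

## 4. Consistency of the Toeplitz quantization

Let $\Gamma(x)=(\pi\hbar)^{-d/2}e^{-|x|^2/\hbar}$, so that $\rho_{\mathcal Qg}=\Gamma*\rho_g$. Since $\mathcal Q\langle\xi\rangle^{-8}=(\Gamma*\langle\cdot\rangle^{-8})(p)\le Cw^2$, positivity gives, for real $g$,

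$$\|w^{-1}(\mathcal Qg)w^{-1}\|\le C\|\langle\xi\rangle^8g\|_\infty.\tag{11}$$

**Lemma 8.** *Let $\nabla V$ be bounded, let $\|\nabla^2V\|_\infty\le CL$ with $L\ge1$, and put $\tilde V=\Gamma*V$. There are linear maps $F_1,\dots,F_d$ such that, for $g\in W^{1,1}$,*

$$\{\tfrac12|p|^2+\tilde V,\mathcal Qg\}=\mathcal Q(-\xi\cdot\nabla_xg+\nabla V\cdot\nabla_\xi g)+D_\xi\cdot F(g),$$

$$\|F(g)\|_1\le CL\min\big(\sqrt\hbar\|g\|_1,\ \hbar\|\nabla g\|_1\big),\qquad\|D_\xi\cdot F(g)\|_1\le CL\sqrt\hbar\|\nabla g\|_1 .$$

*Proof.* Write $G=G_\hbar$. We take $F=F'+F''+F'''$, where

$$F'=\tfrac\hbar2\operatorname{Op}(\nabla_xG*g),\qquad F''=\operatorname{Op}\big(\nabla\tilde V\,(G*g)-G*(g\nabla V)\big),$$

$$F'''(x,y)=\Big(\int_0^1\nabla\tilde V(\theta x+(1-\theta)y)\,d\theta-\nabla\tilde V\big(\tfrac{x+y}2\big)\Big)\mathcal Qg(x,y).$$

The kinetic part of the identity follows from $\xi G=-\frac\hbar2\nabla_\xi G$. The potential part follows from the fundamental theorem of calculus. Each of the three maps satisfies $D_{\xi_j}F(g)=F(\partial_{\xi_j}g)$, so it suffices to bound $F(g)$.

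For a fixed Schwartz function $\chi$, translation and dilation show that

$$\big\|\operatorname{Op}\big(\hbar^{-d}\chi((\cdot-z)/\sqrt\hbar)\big)\big\|_1\ \text{ is finite and independent of $z$ and }\hbar.\tag{12}$$

This bounds $F'$, with the derivative placed on either $G$ or $g$.

The symbol of $F''$ is

$$-\frac12\iint G(z-z_1)G(z-z_2)\big(\nabla V(x_1)-\nabla V(x_2)\big)\big(g(z_1)-g(z_2)\big)\,dz_1dz_2 .$$

Also $G(z-z_1)G(z-z_2)=G_{\hbar/2}(z-\frac{z_1+z_2}2)\,G_{2\hbar}(z_1-z_2)$. By (12),

$$\|F''\|_1\le CL\int G_{2\hbar}(z)\,|z|\,\|g(\cdot+z)-g\|_1\,dz,$$

which gives both bounds for $F''$.

Finally, $F'''(x,y)=\Theta(x,y)(x-y)\mathcal Qg(x,y)$, where

$$\Theta=\int_{-1/2}^{1/2}\!\int_0^1\theta\,\nabla^2\tilde V\big(\tfrac{x+y}2+\theta\theta'(x-y)\big)d\theta'd\theta,\qquad|\partial^\alpha\Theta|\le C_\alpha L\hbar^{-|\alpha|/2}.$$

Consider the operators with kernels $\Theta\,\Pi_z(x,y)$ and $\hbar^{-1/2}\Theta\,(x-y)\Pi_z(x,y)$. Remove the phase of $\Pi_z$, translate, and dilate by $\sqrt\hbar$. After these unitary changes, every Schwartz seminorm of the kernels is $O(L)$. Their unscaled trace norms are therefore at most $CL$.

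Integrating the second operator against $h^{-d}g(z)$ gives the bound $CL\sqrt\hbar\|g\|_1$. The first, together with $(x-y)\mathcal Qg(x,y)=i\hbar(\mathcal Q\nabla_\xi g)(x,y)$, gives $CL\hbar\|\nabla g\|_1$. ∎

## 5. Proof of Theorem 2

Take $L$ from Lemma 5 with $r=\eta$, and put $\lambda=\sqrt L$. The letter $\Lambda$ denotes any quantity of the form $Ce^{C\lambda}$, which agrees with the statement. Write $m=m(\varepsilon)\le2M$.

### Step 1. The quantity to be controlled

Set

$$V=K_\eta*\rho_f,\qquad\tilde H=\tfrac12|p|^2+\tilde V,\qquad H^\flat=\tfrac12|p|^2+K_\hbar*\rho_\gamma,\qquad\mu=\rho_\gamma-\rho_{\mathcal Qf}.$$

Then $H_\gamma=H^\flat+P_\gamma$ and $H^\flat=\tilde H+W$, where $W=W_0+W_1$ and

$$W_0=K_{[\hbar,\eta]}*\rho_\gamma+K_{[\eta,1]}*\mu,\qquad W_1=K_1*\mu .$$

Define a seminorm $n$ and a function $Y$ by

$$n(\mu)=\int_\eta^1\|\phi_{\ell/\sqrt2}*\mu\|_1\,\ell^{-a-2}d\ell+\|\nabla K_1*\mu\|_{\mathcal A},\qquad Y(t)=\eta+n(\mu(t)).$$

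By (5), $W_0$ has cost at most $CY$. Also $\|\nabla W_1\|_{\mathcal A}\le Y$.

For functions, let $\|\cdot\|_{-1}$ be the norm dual to $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty$. For $\ell\le1$ we have

$$\|\phi_\ell*\mu\|_1\le C\min(\ell^d\|\mu\|_1,\ \ell^{d-1}\|\mu\|_{-1}),\qquad |\hat\mu(k)|\le C\langle k\rangle\|\mu\|_{-1}.$$

Hence

$$n(\mu_1+\mu_2)\le C\|\mu_1\|_1+CL\|\mu_2\|_{-1}.\tag{13}$$

In particular $\hbar\le Y\le C$. It will matter that the first term of (13) carries no factor $L$.

### Step 2. The auxiliary state

Let $\gamma_0^\flat=\mathcal Qf_0$ in case 1 and $\gamma_0^\flat=\gamma_0$ in case 2. By (11) or by hypothesis,

$$\gamma^\flat_0=wb_0w,\qquad\|b_0\|\le C,\qquad\|\gamma_0-\gamma_0^\flat\|_1+\|\gamma_0^\flat-\mathcal Qf_0\|_{-1}\le\eta .$$

Let $Z=\tilde V+W_1$ and $B=w^{-1}\{Z,w\}=\{w^{-1},Z\}w$. Lemma 5 and $\|\mu\|_1\le2M$ give $\beta(Z)\le C$, so $\|B\|\le C$ by (3). Define $b$ and $\gamma^\flat$ by

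$$\partial_tb=\{H^\flat,b\}+Bb+bB^*,\qquad b(0)=b_0,\qquad\gamma^\flat=wbw .$$

The equation for $b$ is a bounded perturbation of a unitary evolution. So $b$ is self-adjoint and $\|b(t)\|\le C$.

Since $\{H^\flat,w\}=\{Z,w\}+\{W_0,w\}$ and $wB=B^*w=\{Z,w\}$, Leibniz's rule gives

$$\partial_t\gamma^\flat=\{H^\flat,\gamma^\flat\}+S,\qquad S=-\{W_0,w\}bw-wb\{W_0,w\}.\tag{14}$$

The operator $w^{-1}D_\xi w=-4p\langle p\rangle^{-2}$ is bounded, so $\|S\|_1\le CY$ by (7). Lemma 7 gives $\|\{P_\gamma,\gamma^\flat\}\|_1\le C\hbar\le CY$. By (8),

$$\|\gamma(t)-\gamma^\flat(t)\|_1\le\eta+C\int_0^tY\,ds.\tag{15}$$

In particular $\|\gamma^\flat\|_1+\|w^{-1}\gamma^\flat\|\le C$. Using (7) for $W_0$ and (4) for $W_1$, we obtain the key bound

$$|\operatorname{tr}(\{A,W\}\gamma^\flat)|\le CY\,\|D_\xi A\|.\tag{16}$$

### Step 3. Classical regularization

Let $\Psi_t$ be the flow of $\frac12|\xi|^2+V$. Lemma 5 and Gronwall's lemma in the norm $\lambda|x|+|\xi|$ give

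$$\|\nabla\Psi_t^{\pm1}\|_\infty\le\Lambda,\qquad\|\Phi_t-\Psi_t\|_\infty\le\Lambda\eta.\tag{17}$$

Also, $\Psi_t$ changes momenta by at most $C$.

Let $g_0$ be the convolution of $f_0$ with a standard mollifier supported in $|z|\le\varepsilon$, and let $g(t)=g_0\circ\Psi_t^{-1}$. Then $\|g_0-f_0\|_1\le m$, and

$$\|\nabla g\|_1\le\Lambda m/\varepsilon,\qquad0\le g\le C\langle\xi\rangle^{-8},\qquad|\nabla g|\le\Lambda\varepsilon^{-1}\langle\xi\rangle^{-8}.\tag{18}$$

The forces defining $\Phi$ and $\Psi$ differ by at most $C\eta$. Differentiating $g(t)\circ\Phi_t$ therefore gives

$$\|g(t)-f(t)\|_1\le m+\Lambda\eta/\varepsilon.\tag{19}$$

### Step 4. Observables

Let $\mathcal U_{t,s}$ be conjugation by the propagator of $\tilde H$. Fix $t$ and a function $\varphi(x)$ with $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1$. Put $A(s)=\mathcal U_{s,t}\varphi$, so that $\|A(s)\|\le1$.

Since $\nabla\tilde V$ is bounded, the evolved $x$ and $p$ differ from their free evolutions by bounded operators. Hence $DA(s)$ is bounded. It satisfies

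$$\partial_sD_\xi A=\{\tilde H,D_\xi A\}-D_xA,\qquad\partial_sD_xA=\{\tilde H,D_xA\}+\{\nabla\tilde V,A\}.$$

As $D_\xi A(t)=0$, Lemma 5 and Gronwall's lemma yield

$$\|D_xA(s)\|+\lambda\|D_\xi A(s)\|\le Ce^{C\lambda(t-s)},\qquad0\le s\le t.\tag{20}$$

For $v\in L^1(\mathbb R^{2d})$ put $E(v)=\operatorname{tr}(A(0)\mathcal Qv)-\operatorname{tr}(\varphi\,\mathcal Q(v\circ\Psi_t^{-1}))$. If $v\in W^{1,1}$, Lemma 8 gives

$$E(v)=-\int_0^t\operatorname{tr}\big(D_\xi A(s)\cdot F(v\circ\Psi_s^{-1})\big)ds,\qquad|E(v)|\le\Lambda\min\big(\sqrt\hbar\|v\|_1,\ \hbar\|\nabla v\|_1\big).$$

The first of these two bounds extends to $L^1$ by density. Apply it to $f_0-g_0$, and apply the second to $g_0$. Since $\varepsilon\ge\sqrt\hbar$, we get $|E(f_0)|\le\Lambda\sqrt\hbar\,m$.

Moreover $\operatorname{tr}(\varphi\mathcal Qv)=\int(\Gamma*\varphi)v$, and $\Gamma*\varphi$ is $1$-Lipschitz. With (17), this gives

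$$|\operatorname{tr}(A(0)\mathcal Qf_0)-\operatorname{tr}(\varphi\mathcal Qf(t))|\le\Lambda(\eta+\sqrt\hbar\,m).\tag{21}$$

### Step 5. Closing the weak estimate

Let $\mu_1$ be the density of $\gamma(t)-\gamma^\flat(t)+\int_0^t\mathcal U_{t,s}S(s)\,ds$, and let $\mu_2=\mu(t)-\mu_1$. By (15), $\|\mu_1\|_1\le\eta+C\int_0^tY\,ds$.

We have $\partial_sA=\{H^\flat,A\}+\{A,W\}$, and the source $\{A,W\}$ is bounded. Differentiate $\operatorname{tr}(A\gamma^\flat)$ in the interaction picture of $H^\flat$, using (14). The result is

$$\int\varphi\mu_2=\operatorname{tr}\big(A(0)(\gamma_0^\flat-\mathcal Qf_0)\big)+\big[\operatorname{tr}(A(0)\mathcal Qf_0)-\operatorname{tr}(\varphi\mathcal Qf(t))\big]+\int_0^t\operatorname{tr}(\{A,W\}\gamma^\flat)\,ds .$$

Use (20) for the first term, (21) for the second, and (16) with (20) for the third. Taking the supremum over $\varphi$,

$$\|\mu_2\|_{-1}\le\Lambda(\eta+\sqrt\hbar\,m)+\frac C\lambda\int_0^te^{C\lambda(t-s)}Y(s)\,ds .$$

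By (13) and $L=\lambda^2$,

$$Y(t)\le\Lambda(\eta+\sqrt\hbar\,m)+C\lambda\int_0^te^{C\lambda(t-s)}Y(s)\,ds .$$

Gronwall's lemma for $e^{-C\lambda t}Y(t)$ now gives

$$\sup_{[0,T]}Y\le\Lambda(\eta+\sqrt\hbar\,m).\tag{22}$$

### Step 6. The trace norm

By Lemma 8,

$$\partial_t\mathcal Qg=\{H_\gamma,\mathcal Qg\}-\{W,\mathcal Qg\}-\{P_\gamma,\mathcal Qg\}-D_\xi\cdot F(g).$$

By (4), (7), (11) and (18),

$$\|\{W,\mathcal Qg\}\|_1\le CY\big(\|w^{-1}\mathcal Q\nabla_\xi g\|+\|\nabla_\xi g\|_1\big)\le\Lambda Y/\varepsilon .$$

By Lemmas 7 and 8, the last two terms have trace norms at most $C\hbar$ and $\Lambda\sqrt\hbar\,m/\varepsilon$. So (8) and (22) give

$$\|\gamma(t)-\mathcal Qg(t)\|_1\le\delta+m+\frac\Lambda\varepsilon(\eta+\sqrt\hbar\,m).$$

Adding (19) proves (1). ∎

## 6. Proof of Corollary 3

**Husimi functions.** Suppose $\gamma_0\le Mw^2$ and $\operatorname{tr}(\langle p\rangle^8\gamma_0)\le C$. The Husimi function $f_0$ satisfies $f_0\le M\operatorname{Tr}(\Pi_zw^2)\le C\langle\xi\rangle^{-8}$. Since $\int\varphi f_0=\operatorname{tr}(\gamma_0\mathcal Q\varphi)$, also $\int\langle\xi\rangle^8f_0\le C$. So (2) holds.

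Let $\tau_z$ denote phase-space translation of operators, which is generated by $D$. Then

$$\mathcal Qf_0=\int G_{2\hbar}(z)\,\tau_z\gamma_0\,dz.\tag{23}$$

In both operator and trace norm, $\tau_zA-A$ is bounded by $|z|$ times the norm of $DA$.

**(a), upper bound.** For a projection, $\gamma_0\le Mw^2$ means $\|w^{-1}\gamma_0\|^2\le M$. Hence $\operatorname{tr}(\langle p\rangle^8\gamma_0)\le M^2$, and the preceding paragraph applies.

By (23), $\delta\le C\sqrt\hbar$. The Husimi map commutes with translations and contracts the trace norm into $L^1$, so $m(\varepsilon)\le M\varepsilon$. Next,

$$\big|\operatorname{tr}\big(A(2\gamma_0-\tau_z\gamma_0-\tau_{-z}\gamma_0)\big)\big|=\big|\operatorname{tr}\big((A-\tau_zA)(\gamma_0-\tau_z\gamma_0)\big)\big|\le M|z|^2\|DA\| .$$

As $G_{2\hbar}$ is even, $\|\gamma_0-\mathcal Qf_0\|_{-1}\le C\hbar$. Apply case 2 of Theorem 2 with $\eta=C\hbar$ and $\varepsilon=\sqrt\hbar$. If $C\hbar>1$ the claim is trivial.

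**(a), lower bound.** Put $Q=\mathcal Qf(t)$ and $F=G_\hbar*f(t)$. Since $\gamma=\gamma(t)$ is a projection,

$$\|\gamma-Q\|_1\ge\operatorname{tr}\big((2\gamma-1)(\gamma-Q)\big)=\operatorname{tr}\big((\gamma-Q)^2\big)+\operatorname{tr}(Q-Q^2)\ge\int F(1-F).$$

We have $0\le F\le\min(1,C\langle\xi\rangle^{-8})$ and $|\nabla F|\le C\hbar^{-1/2}$. Consider a line in the direction $\xi_1$.

* If $F\le\frac12$ on the line, then $\int F(1-F)\,d\xi_1\ge\frac12\int F\,d\xi_1$.
* Otherwise $F$ takes the value $\frac12$ on it, so $\int F(1-F)\,d\xi_1\ge c\sqrt\hbar\ge c'\sqrt\hbar\int F\,d\xi_1$.

Integrate over all such lines and use $\int F=\operatorname{tr}\gamma_0\ge1/M$.

**(b).** Here $\delta=0$ and $m(\varepsilon)\le\varepsilon\operatorname{Per}(\Omega)$, so Theorem 2 gives the upper bound.

For an indicator function $f$, put

$$J_\tau(f)=\|f\|_1-\int f\,(G_\tau*f)=\frac12\int G_\tau(z)\|f(\cdot+z)-f\|_1\,dz .$$

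Then $\operatorname{tr}((\mathcal Qf(t))^2)=|\Omega|-J_{2\hbar}(f(t))$. Since $\operatorname{tr}(\gamma^2)$ is conserved and $\|\gamma\|,\|\mathcal Qf\|\le1$,

$$2\|\gamma(t)-\mathcal Qf(t)\|_1\ge J_{2\hbar}(f(t))-J_{2\hbar}(f_0)\ge J_{2\hbar}(f(t))-C_0\sqrt\hbar .$$

Let $\sigma=|\Omega|/(4C_0+8)$. For $\hbar\le\sigma^2$, choose an integer $N$ with $\sigma\le N\sqrt\hbar\le2\sigma$.

In the repulsive case, $\|\rho_f(t)\|_{L^{5/3}}\le Ct^{-3/5}$ [IR]. The constant is controlled by the supremum, mass and second moments of $f_0$, so the bound passes to our solution by approximation and uniqueness. Thus, for large $t$,

$$\|G_{2N^2\hbar}*f(t)\|_\infty\le C_\sigma\|\rho_f(t)\|_{L^{5/3}}\le\tfrac12.$$

The triangle inequality gives $J_{N^2\tau}\le NJ_\tau$. Therefore $J_{2\hbar}(f(t))\ge|\Omega|/(2N)\ge(C_0+2)\sqrt\hbar$, which proves the lower bound. ∎

## 7. Proof of Theorem 4

Let $I(t)=\int_0^t\beta(K*\rho_\gamma)\,ds$. By (3), $\|w^{-1}U(t)w\|\le e^{CI(t)}$. Hence

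$$\gamma(t)\le Me^{CI}w^2,\qquad\operatorname{tr}(\langle p\rangle^8\gamma(t))\le Me^{CI}.$$

In the momentum representation, $\rho_\gamma(\hbar x)=\langle e_x,w^{-1}\gamma w^{-1}e_x\rangle$ with $e_x(\xi)=e^{-ix\cdot\xi}\langle\xi\rangle^{-4}$. Since $\langle\xi\rangle^{9/4-4}\in L^2(\mathbb R^3)$, the map $x\mapsto e_x\in L^2$ has finite Hölder norm of order $9/4$. Thus

$$\|\rho_\gamma(\hbar\,\cdot)\|_{C^{9/4}}\le Ce^{CI}.\tag{24}$$

It remains to bound $I(T)$.

**The case $\hbar\ge\hbar_0>0$.** This is the standard persistence of regularity; see [Ca, Theorem 8.1]. We recall why the bound is uniform. Write $\gamma=\sum_j|\psi_j\rangle\langle\psi_j|$ and $\psi=(\psi_j)_j$. Hardy's inequality and interpolation give

$$\|(K*|\psi|^2)\psi\|_{H^4}\le C\|\psi\|_{H^1}^2\|\psi\|_{H^4},\qquad\|K*|\psi|^2\|_{W^{4,\infty}}\le C\|\psi\|_{H^4}^2 .$$

Conservation of mass and energy bounds $\|\psi\|_{H^1}$. Gronwall's lemma then gives $I(T)\le C(M,T,\hbar_0)$. In particular, $I$ is finite and continuous for every $\hbar$.

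**The case of small $\hbar$.** Let $f_0$ be the Husimi function of $\gamma_0$. By (23), $\|\gamma_0-\mathcal Qf_0\|_{-1}\le C\sqrt\hbar$. Apply (22) in case 2, with $\eta=C\sqrt\hbar$ and $\varepsilon=1$. This gives $n(\mu)\le\Lambda\sqrt\hbar\le C\hbar^{1/3}$.

Put $r=\hbar^{1/9}\ge\eta$ and decompose

$$K*\rho_\gamma=\big(K_r*\rho_{\mathcal Qf}+K_1*\mu\big)+K_{[r,1]}*\mu+K_{[\hbar,r]}*\rho_\gamma+K_{[0,\hbar]}*\rho_\gamma .$$

We bound $\beta$ of each of the four terms.

1. The first is at most $C$, by Lemma 5.
2. The second is at most $Cr^{-3}n(\mu)\le C$, by (5) and $\beta(\phi_{\ell/\sqrt2})\le C/\ell$.
3. The third is at most $Cr\|\rho_\gamma\|_\infty\le Cre^{CI}$.
4. By scaling, the fourth is at most $C\hbar\|K_{[0,1]}*(\rho_\gamma(\hbar\,\cdot))\|_{C^4}$. For $\ell\le1$ we have $\|\phi_\ell*v\|_{C^4}\le C\ell^{5/4}\|v\|_{C^{9/4}}$, and $\int_0^1\ell^{5/4-2}d\ell<\infty$. By (24), this term is at most $C\hbar e^{CI}$.

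Thus $I'\le C_1+C_1\hbar^{1/9}e^{C_1I}$, with $C_1=C_1(M,T)$. Choose $\hbar_0$ so small that $C_1\hbar_0^{1/9}e^{C_1(C_1+1)T}<1$. By continuity, $I(t)\le(C_1+1)t$ on $[0,T]$ for all $\hbar\le\hbar_0$. ∎

## References

* [BPS] N. Benedikter, M. Porta, B. Schlein, *Mean-field evolution of fermionic systems*, Comm. Math. Phys. 331 (2014).
* [BPSS] N. Benedikter, M. Porta, C. Saffirio, B. Schlein, *From the Hartree dynamics to the Vlasov equation*, Arch. Ration. Mech. Anal. 221 (2016).
* [Ca] F. Castella, *$L^2$ solutions to the Schrödinger–Poisson system*, Math. Models Methods Appl. Sci. 7 (1997).
* [CLS1] J. Chong, L. Lafleche, C. Saffirio, *Global-in-time semiclassical regularity for the Hartree–Fock equation*, arXiv:2202.13998.
* [CLS2] J. Chong, L. Lafleche, C. Saffirio, *On the $L^2$ rate of convergence in the limit from the Hartree to the Vlasov–Poisson equation*, J. Éc. polytech. Math. 10 (2023).
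* [CY] J. Chong, Z. You, *A gauge-covariant semiclassical limit from the magnetic Hartree–Fock equation to the magnetic Vlasov–Poisson equation*, arXiv:2609.16511.
* [HH] S. Hadama, Y. Hong, *Strong semiclassical limit of the scattering states for the Hartree equation*, arXiv:2612.11215.
* [IL] M. Iacobelli, L. Lafleche, *Enhanced stability in quantum optimal transport pseudometrics: from Hartree to Vlasov–Poisson*, arXiv:2401.05773.
* [IR] R. Illner, G. Rein, *Time decay of the solutions of the Vlasov–Poisson system in the plasma physical case*, Math. Methods Appl. Sci. 19 (1996).
* [La] L. Lafleche, *Propagation of moments and semiclassical limit from Hartree to Vlasov equation*, J. Stat. Phys. 177 (2019).
* [Lo] G. Loeper, *Uniqueness of the solution to the Vlasov–Poisson system with bounded density*, J. Math. Pures Appl. 86 (2006).
* [LP] P.-L. Lions, B. Perthame, *Propagation of moments and regularity for the 3-dimensional Vlasov–Poisson system*, Invent. Math. 105 (1991).
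* [LS] L. Lafleche, C. Saffirio, *Strong semiclassical limits from Hartree and Hartree–Fock to Vlasov–Poisson equations*, Anal. PDE 16 (2023); arXiv:2003.02926.
* [Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.
* [Sm] M. Smith, *The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering*, arXiv:2607.22490.
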